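\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,a4wide,hyperref}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\WD}{\mathrm{WD}}
\newcommand{\rec}{\mathrm{rec}}
\newcommand{\As}{\mathrm{As}}
\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\fl}{\mathrm{fl}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
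\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\title{Local--global compatibility for automorphic representations of low weight}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $r$ be the $p$-adic Galois representation attached to a weakly regular, odd, conjugate self-dual cusp form on $\GL_n$ over a CM field. Assuming only that $r$ is irreducible over the cyclotomic tower, we show that $r$ is de Rham, that it satisfies local--global compatibility, including monodromy, at every finite place, and that its adjoint Bloch--Kato Selmer group vanishes.
\end{abstract}
\maketitle

\section{Introduction}
Galois representations attached to automorphic forms of irregular weight are constructed by congruences, and congruences preserve neither the monodromy operator nor the de Rham property. The first examples come from Hilbert modular forms of partial weight one. For these, Newton \cite{New} showed that the monodromy is non-zero at Steinberg places $v\nmid p$. He assumed that $p$ is unramified in the base field, that the form is unramified above $p$ with distinct Satake parameters, and that the residual representation is irreducible. We treat the corresponding problem for $\GL_n$, at all finite places and with none of these assumptions.

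Let $F$ be a CM field with maximal totally real subfield $F^+$, let $n\ge2$, and let $\pi$ be a unitary cuspidal automorphic representation of $\GL_n(\A_F)$. We say that $\pi$ is \emph{of unitary type} if its partial Asai $L$-function $L(s,\pi,\As^{(-1)^{n-1}})$ has a pole at $s=1$. In the language of \cite{FP}, $\pi$ is conjugate self-dual and odd. We say that $\pi$ is \emph{weakly regular} if, for each $\tau:F\to\C$, the parameter of $\pi_\tau$ is $\bigoplus_i(z/\bar z)^{a_{\tau,i}}$, where $a_{\tau,i}\in\frac{n-1}2+\Z$ and no value is taken more than twice. Let $l(\pi)$ be the number of repeated values, summed over the infinite places of $F$. By \emph{low weight} we mean $l(\pi)>0$.

Fix a prime $p$ and an isomorphism $\iota:\overline{\Q}_p\to\C$. Write $\rec(\pi_v)$ for the Weil--Deligne representation over $\overline{\Q}_p$ attached to $\pi_v|\det|^{(1-n)/2}$ by the local Langlands correspondence and $\iota$. The following theorem combines work of Boxer \cite{Box}, Goldring--Koskivirta \cite{GK}, Pilloni--Stroh \cite{PS}, Fakhruddin--Pilloni \cite[\S9]{FP} and Boxer--Pilloni \cite{BP}.

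\begin{theorem}\label{known}
Let $\pi$ be weakly regular and of unitary type. There is a continuous semisimple representation $r=r_{p,\iota}(\pi):G_F\to\GL_n(\overline{\Q}_p)$, with $r^c\cong r^\vee(1-n)$ and Hodge--Tate--Sen weights $\frac{n-1}2-a_{\tau,i}$, such that
\begin{equation}\label{lgc}
\WD(r|_{G_{F_v}})^{F\text{-}ss}\cong\rec(\pi_v)
\end{equation}
in each of the following cases:
\begin{itemize}
\item $v\nmid p$ and $\pi_v$ is unramified;
\item $v|p$ and $\pi_v$ is a principal series induced from $n$ distinct characters (then $r|_{G_{F_v}}$ is potentially crystalline).
\end{itemize}
\end{theorem}

If $l(\pi)=0$, then $r$ is de Rham and \eqref{lgc} holds for all $v$, by the work of many authors completed in \cite{Car}. We prove the same in low weight. Recall that conjugate self-duality extends $\ad r$ to a representation of $G_{F^+}$.

\begin{theorem}\label{main}
Let $\pi$ be weakly regular and of unitary type, and let $r=r_{p,\iota}(\pi)$. Suppose that
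\begin{equation*}
r|_{G_{F(\zeta_{p^\infty})}}\text{ is irreducible.}\tag{Irr}
\end{equation*}
Then:
\begin{enumerate}
\item $r$ is de Rham at every place above $p$.
\item The isomorphism \eqref{lgc} holds at every finite place $v$, including those above $p$.
\item $H^1_f(F^+,\ad r)=0$.
\end{enumerate}
\end{theorem}

\subsection{The hypothesis}
It is conjectured that $r$ is always irreducible, in which case (Irr) fails only when $\pi$ is induced from a subfield of $F(\zeta_{p^\infty})$. We do not prove this conjecture, and we cannot remove (Irr). It is the hypothesis under which Thorne \cite{Tho} proves part (3) in regular weight. The prime $p$ may be $2$, the field $F$ and the representation $\pi$ may be arbitrarily ramified, and the residual representation may be trivial. Like Theorem \ref{known}, our theorem uses Mok's classification \cite{Mok}, and so depends on the results assumed there.

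\subsection{Sketch of proof}
We apply Taylor--Wiles patching, at a point of characteristic zero, to the coherent cohomology of a unitary Shimura variety. The patched Hecke algebra $A$ is the quotient of a power series ring by at most $l(\pi)$ elements. We would like to know that each component of $\Spec A$ is smooth over a product of components of local deformation spaces. This follows by counting dimensions, provided that $A$ satisfies the right local condition at $p$. There are then three steps.

First, we patch the higher Coleman theory of \cite{BP}. This shows that the Galois representations over $A$ are trianguline for every refinement of $\pi$. Secondly, we replace $r$ by $r\otimes\theta$, where $\theta$ is induced from a character and has large dimension $d$. For representations with so many triangulations, failing to be de Rham costs more parameters than it gains. This gives the local condition at $p$, and hence the structure of $A$.

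Finally, the presentation of $A$ shows that the local components which occur are not very singular: their embedding codimension is $O(d)$. We choose a second $\theta$ which is trivial at $v$. If the monodromy of $r$ at $v$ were too small, the relevant component at $r|_{G_{F_v}}^{\oplus d}$ would be more singular than this bound allows.

Section \ref{notred} contains the reductions, and Section \ref{local} the two local results. The patching is carried out in Section \ref{patch}, and the proof is completed in Section \ref{end}.

\subsection{Other approaches}
Newton's proof combines a $p$-adic form of Mazur's principle with Kassaei's gluing of overconvergent forms. Luu \cite{Luu} observed that monodromy can be detected by automorphy lifting theorems. This was developed by Allen--Newton \cite{AN} and Matsumoto \cite{Mat} for regular representations without self-duality, and it needs hypotheses at $p$ and on the residual representation. For such representations, A'Campo, Hevesi, Thorne and Whitmore \cite{AHTW} have recently proved compatibility at $p$ up to semisimplification, and the vanishing of many adjoint Selmer groups. In low weight, cases of (3) for abelian surfaces are due to Calegari, Geraghty and Harris \cite{CGH}.

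Several ideas in our proof are borrowed. Patching in several degrees is due to Calegari--Geraghty \cite{CG}, and the use of ultraproducts to Scholze. Patching without residual hypotheses comes from \cite{Pan,NT}, and our auxiliary places are those of \cite{Tho}. The simultaneous use of all refinements appears in \cite{Jor,New,BP}. Tensoring with an induced character is a device of Harris \cite{HarSym}.

\subsection{Examples}
Parts (1) and (2) also hold, under (Irr), for the weakly regular, odd, essentially self-dual representations over totally real fields considered in \cite[\S9]{FP}. To see this, make a quadratic CM base change in which $v$ splits, and twist. For a Hilbert modular form of partial weight one, either (Irr) holds or the form is induced from a character, so no hypothesis remains.

A new case is that of Siegel cusp forms of genus two and weight $(k,2)$ with cuspidal transfer to $\GL_4$. These include the forms expected to correspond to abelian surfaces. By \cite{Wei}, (Irr) holds for a set of primes $p$ of density one. For these $p$ we obtain \eqref{lgc} at all places, whatever the level.

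\section{Notation and reductions}\label{notred}
From now on $\pi$ and $\Pi$ denote weakly regular cuspidal representations of unitary type. We write $r(\pi)$ for $r_{p,\iota}(\pi)$, and $r_v$ for $r|_{G_{F_v}}$. The cyclotomic character has Hodge--Tate weight $-1$. We let $k$ be an algebraically closed extension of $\overline{\Q}_p$, which is specified in \S\ref{functor}.

\subsection{Weil--Deligne representations}\label{WD}
A Weil--Deligne representation $V$ is \emph{generic} if $\Hom(V,V(1))=0$. The representations $\rec(\pi_v)$ are generic \cite[\S1.1]{All}, and a generic Frobenius-semisimple representation is determined by its semisimplification.

For a prime power $q$, let $\X_n$ be the $k$-scheme of pairs $(\Phi,\NN)\in\GL_n\times\mathfrak{gl}_n$ with $\Phi\NN=q^{-1}\NN\Phi$. It has pure dimension $n^2$, and the generic pairs are dense (see \cite[\S1.3]{BLGGT}). Let $m_\alpha$ be the multiplicity of $\alpha$ as an eigenvalue of $\Phi$, and put
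\[\nu=\sum_{i\ge1}\operatorname{rank}\NN^i,\qquad \mu=\sum_{i\ge1}\sum_\alpha\min(m_\alpha,m_{q\alpha},\dots,m_{q^i\alpha}).\]
Then $\nu\le\mu$, with equality if and only if $(\Phi^{ss},\NN)$ is generic. The function $\mu$ can only increase under specialisation. It satisfies $\mu(x^{\oplus d})=d\mu(x)$, and it is additive on direct sums in which no ratio of eigenvalues from different summands lies in $q^{\Z}$.

A \emph{branch} of a scheme at a point is a reduced irreducible component of the spectrum of the completed local ring. Its \emph{excess} is its embedding dimension minus its dimension. Excess is additive in products. A branch of $\X_n$ is \emph{stationary} if $\mu$ is constant on it. At the generic point of any branch of $\X_n$ we have $\nu=\mu$.

\subsection{Base change and induction}\label{BC}
A \emph{cyclic step} is an extension $F'=FF'^+$, where $F'^+/F^+$ is totally real and cyclic of prime degree. We have
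\begin{equation}\label{asai}
L(s,\pi_{F'},\As^\pm)=\prod_\psi L(s,\pi,\As^\pm\otimes\psi),
\end{equation}
where $\psi$ runs over the characters of $\mathrm{Gal}(F'^+/F^+)$. No factor vanishes at $s=1$ \cite{Sha}. So if the base change $\pi_{F'}$ of \cite{AC} is cuspidal, it is again of unitary type. We may prescribe $F'^+$ at finitely many places. If we also make it ramify at a new auxiliary place, then cuspidality and (Irr) are preserved.

\begin{definition}
Let $\ell$ be a prime, possibly equal to $p$. We say that $\pi$ is \emph{prepared at $\ell$} if:
\begin{itemize}
\item $F$ contains an imaginary quadratic field $K_0$ in which $p$ and $\ell$ split;
\item $F/F^+$ is unramified at all finite places, and $\pi$ is ramified only at places split over $F^+$;
\item $\pi_v$ has an Iwahori-fixed vector for all $v|p\ell$.
\end{itemize}
\end{definition}

Any $\pi$ becomes prepared at $\ell$ after finitely many cyclic steps. If $v\nmid p\ell$, or if $\pi_v$ has an Iwahori-fixed vector, we can achieve this without changing the completion at $v$, and so that $v$ splits over $F^+$.

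\begin{lemma}\label{ind}
Let $\pi$ be prepared at $\ell$ and satisfy \textup{(Irr)}. Let $K\subset F$ be imaginary quadratic and let $d$ be an odd prime. There is a representation $\Pi$ of $\GL_{nd}(\A_F)$, prepared at $\ell$ and satisfying \textup{(Irr)}, with $l(\Pi)=d\,l(\pi)$ and $r(\Pi)=r(\pi)\otimes\theta$, where $\theta$ is induced from an algebraic Hecke character. For $v|p\ell$ we have
\[\Pi_v=\pi_v\chi_{v,1}\times\dots\times\pi_v\chi_{v,d},\qquad\theta_v=\textstyle\bigoplus_i\theta_{v,i},\]
with $\chi_{v,i}$ unramified. Moreover:
\begin{enumerate}
\item If $\ell$ is inert in $K$, then $\chi_{v,i}=1$ for $v|\ell$.
\item If $p$ and $\ell$ split in $K$, we can arrange that for $v|p$ the $\theta_{v,i}$ have parallel weights which are as far apart as we wish, and that for $v|p\ell$ the ratios $\chi_{v,i}/\chi_{v,j}$, $i\ne j$, avoid a given finite set.
\end{enumerate}
\end{lemma}
\begin{proof}
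Choose a large prime $\ell'$ which splits completely in $F(\zeta_d,p^{1/d},\ell^{1/d})$. Let $L\subset\Q(\zeta_{\ell'})$ have degree $d$. Then $L$ is totally real, and $p$ and $\ell$ split in it. For any integers $(b_\sigma)_{\sigma:L\to\mathbb{R}}$ there is an automorphic character $\xi$ of $U(1)_{KL/L}$ of that infinity type which is trivial on the maximal compact subgroups at all finite places prime to $\ell'$. Let $\chi$ be the character $y\mapsto\xi(y/\bar y)$, composed with the norm from $FL$ to $KL$. Let $\Pi$ be the automorphic induction of $\pi_{FL}\otimes\chi$.

Take the $b_\sigma$ far apart. Then $\Pi$ is cuspidal and weakly regular, and $l(\Pi)=d\,l(\pi)$. Its Asai $L$-function is that of $\pi_{FL}$ times Rankin--Selberg $L$-functions which do not vanish at $1$. As $nd\equiv n$ mod $2$, it is of unitary type. The constituents of $r(\Pi)|_{G_{FL}}$ have different weights, so $r(\Pi)$ is irreducible. For the same reason a self-twist of $r(\Pi)$ by a character of $\mathrm{Gal}(F(\zeta_{p^\infty})/F)$ gives one of $r(\pi)|_{G_{FL}}$, and is therefore trivial. This proves (Irr).

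In case (1), $U(1)$ is compact at the places above $\ell$. In case (2), the $p$-adic and $\ell$-adic avatars of $\chi$ have parallel weights $\pm b_\sigma$ at the places above $v$, and these determine the valuations of the $\chi_{v,i}(\varpi_v)$.
\end{proof}

We will prove the following three statements, in Sections \ref{patch}, \ref{end} and \ref{local} respectively.

\begin{proposition}\label{ss}
For any $\pi$ and any $v\nmid p$ we have $\WD(r(\pi)_v)^{ss}\cong\rec(\pi_v)^{ss}$.
\end{proposition}

\begin{proposition}\label{key}
Let $\pi$ be prepared at $\ell$ and satisfy \textup{(Irr)}.
\begin{enumerate}
\item For $v|p$, the representation $r(\pi)_v$ is semistable and $\WD(r(\pi)_v)^{ss}\cong\rec(\pi_v)^{ss}$.
\item For $v|\ell$, the scheme $\X_n$ has a stationary branch at $\WD(r(\pi)_v)$ of excess at most $l(\pi)$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{branch}
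Let $x\in\X_n(k)$ and $c\ge0$. Suppose that for infinitely many odd $d$ the scheme $\X_{nd}$ has a stationary branch at $x^{\oplus d}$ of excess at most $cd$. Then $\nu(x)=\mu(x)$.
\end{proposition}

\begin{lemma}\label{reduction}
These three propositions imply parts (1) and (2) of Theorem \ref{main}.
\end{lemma}
\begin{proof}
Part (1) follows from Proposition \ref{key}(1) by base change.

We next prove \eqref{lgc} up to semisimplification for $v|p$. We may assume that $v$ splits over $F^+$. It suffices to compare the traces of an element $\sigma\in W_{F_v}$ of non-zero valuation. Choose a finite Galois extension $L_2/F_v$ over which inertia acts trivially on $\rec(\pi_v)^{ss}$. After enlarging $L_2$ by an unramified extension, it is unramified over $L_1=L_2^{\sigma}$. By \cite[Lemma 4.1.2]{CHT}, $L_2$ is a completion of $F_2=FF_2^+$, where $F_2^+/F^+$ is totally real, Galois and soluble, and preserves (Irr). Let $F_1$ be the fixed field of $\sigma$ in $F_2$.

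We claim that $r|_{G_{F_1}}=r(\pi_1)$ for some $\pi_1$. We descend $\pi_{F_2}$ one cyclic step at a time. By \eqref{asai}, a descent $\pi'$ has a pole in some $L(s,\pi',\As^{(-1)^{n-1}}\otimes\psi)$. The totally even character $\psi$ is the restriction of a finite order Hecke character of the CM field. So a twist of $\pi'$ is of unitary type, and $\pi'$ has a Galois representation. By Schur's lemma we can choose $\pi'$ so that this is the restriction of $r$. Then $\pi'$ is conjugate self-dual, and \eqref{asai} shows that its Asai pole has the right sign. This proves the claim.

Now apply Proposition \ref{ss} to $\pi$ and $\pi_1$, with a prime other than $p$. It shows that the parameter of $\pi_1$ at $L_1$ has the same semisimplification as $\rec(\pi_v)|_{W_{L_1}}$. In particular $\pi_1$ has an Iwahori-fixed vector there. Since $\sigma\in W_{L_1}$, Proposition \ref{key}(1) gives the equality of traces.

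It remains to show that $\WD(r_v)^{F\text{-}ss}$ is generic, for any prime $\ell$ and any $v|\ell$. This may be checked after a finite extension. So we may assume that $\pi$ is prepared at $\ell$, and that $F$ contains an imaginary quadratic field in which $\ell$ is inert. Put $x=\WD(r_v)$. For each odd prime $d$, Lemma \ref{ind}(1) gives $\Pi$ with $l(\Pi)=d\,l(\pi)$ such that $\WD(r(\Pi)_v)$ is a Tate twist of $x^{\oplus d}$. Apply Proposition \ref{key}(2) to $\Pi$, and then Proposition \ref{branch}.
\end{proof}

\section{Local deformation spaces}\label{local}
\subsection{Singularities and monodromy}
\begin{proof}[Proof of Proposition \ref{branch}]
Let $d=2s+1$ be large and let $\B$ be the given branch. The group $\GL_d(k)$ fixes $x^{\oplus d}$. It has no proper subgroup of finite index, so it preserves $\B$. The tangent space $T$ of $\B$ is thus a subrepresentation of $T_x\X_n\otimes\mathfrak{gl}_d$, and
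\[T=(T'\otimes\mathfrak{sl}_d)\oplus T'',\qquad\dim T',\dim T''\le2n^2.\]
Since $n^2d^2\le\dim T\le n^2d^2+cd$, we must have $\dim T'=n^2$. The excess of $\B$ is therefore $e=\dim T''-n^2\le n^2$.

Let $Z$ be the centre of $L=\GL_2^s\times\GL_1\subset\GL_d$. The fixed locus $\B^Z$ is cut out by the $n^2(d^2-\dim L)$ coordinates of non-zero weight. So it has dimension at least $n^2\dim L$, and embedding dimension $n^2\dim L+e$. It lies in $\X_{2n}^s\times\X_n$, which has dimension $n^2\dim L$. Hence it contains a product of branches whose excesses add up to at most $e$.

Every branch is stable under infinitesimal scaling of $\Phi$, so $\mu$ is additive at the generic point of this product. As $\B$ is stationary, so is each factor. For $s>n^2$ one of the first $s$ factors has excess zero. We have found a \emph{smooth} stationary branch $\mathcal C$ of $\X_{2n}$ at $x\oplus x$.

The off-diagonal blocks of the tangent space of $\mathcal C$ lie in $T'$. So the fixed locus in $\mathcal C$ of the diagonal torus of $\GL_2$ is smooth of dimension at least $2n^2$. By symmetry it is $\mathcal D\times\mathcal D$ for a smooth branch $\mathcal D$ of $\X_n$ at $x$, and $\mathcal D$ is stationary as before. Since $\nu=\mu$ at the generic point of $\mathcal D$, it is enough to show that $\nu$ is constant along any arc $x_u=(\Phi_u,\NN_u)\in\mathcal D(k[[u]])$.

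Let $\dot x_u$ be the derivative of the arc. Then $\dot x_u\otimes E_{11}$ is tangent to $\mathcal C$ along $x_u\oplus x_u$. The group $\GL_2$ fixes this arc, so $\dot x_u\otimes E_{12}$ is tangent too. By smoothness it extends to a tangent vector along the $k[[u,t]]$-point $((1+t)\Phi_u,\NN_u)\oplus x_u$. The upper right block $(a,b)$ of the extension satisfies the linearised equation
\[(1+t)\Phi_ub\Phi_u^{-1}-q^{-1}b=q^{-1}[\NN_u,a\Phi_u^{-1}].\]
Let $M$ be the cokernel of $\ad\NN_u$ on $\mathfrak{gl}_n[[u]]$. The class $\sum b_it^i$ of $b$ in $M[[t]]$ is killed by $t+f$, where $f=1-q^{-1}\mathrm{Ad}\,\Phi_u^{-1}$. That is, $fb_0=0$ and $b_i=-fb_{i+1}$. All the $b_i$ lie in the $f$-power torsion of $M$, which is killed by a fixed power of $f$, so they vanish.

Setting $t=0$ gives $\dot\NN_u\in[\mathfrak{gl}_n[[u]],\NN_u]$. Integrating, we find that $\NN_u$ is conjugate to $\NN_0$.
\end{proof}

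\subsection{Representations with many triangulations}\label{types}
Let $K/\Q_p$ have degree $f$, and normalise valuations so that a uniformiser of $K$ has valuation $1$. Let $\mathcal R(\alpha,h)$ be the crystalline $(\varphi,\Gamma)$-module of rank one with linearised Frobenius eigenvalue $\alpha$ and weights $h=(h_\tau)$. Its degree is $\mathrm{val}(\alpha)-\sum h_\tau$.

Put $N=nd$. For $1\le i\le d$ and $\tau:K\to\overline{\Q}_p$, fix a multiset $\mathbf h_{\tau,i}$ of $n$ integers, all smaller than those of $\mathbf h_{\tau,i+1}$. Fix also pairwise disjoint multisets $\mathbf v_i$ of $n$ rational numbers, with $\sum\mathbf v_i=\sum_\tau\sum\mathbf h_{\tau,i}$. Let $\fl(\mathbf h)$ be the dimension of the variety of Hodge filtrations with weights $\mathbf h=(\bigcup_i\mathbf h_{\tau,i})_\tau$. Thus
\[\fl(\mathbf h)=\sum_i\fl(\mathbf h_i)+fn^2\tbinom d2.\]
Semistable lifting spaces of weight $\mathbf h$ have pure dimension $N^2+\fl(\mathbf h)$ \cite[Theorem 3.3.4]{Kis}.

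Call an $N$-dimensional representation $V$ of $G_K$ \emph{well refined} if it has Sen weights $\mathbf h$ and the following holds. For every ordering of $\{1,\dots,d\}$, the module $D_{\mathrm{rig}}(V)$ has a triangulation with graded pieces $\mathcal R(\alpha_s,h_s)$, such that the successive $n$-tuples of the $\mathrm{val}(\alpha_s)$ are the $\mathbf v_i$ in that order.

\begin{proposition}\label{dimp}
Suppose that $d>2n^2(f+1)+1$. Let $W$ be an irreducible reduced affinoid with a quasi-finite map to a space of framed representations of $G_K$. If all points of $W$ are well refined, then $\dim W\le N^2+\fl(\mathbf h)$. If equality holds, all points of $W$ are semistable, with Frobenius eigenvalues the $\alpha_s$.
\end{proposition}
\begin{proof}
Let $V$ be well refined, and let $D_j$ be the step of rank $nj$ in the triangulation for the natural ordering. Its degree is $\ge0$, since $D_{\mathrm{rig}}(V)$ is \'etale. It is also $\le0$, since the $\mathbf h_i$ with $i\le j$ are the smallest weights available. So $D_j$ is \'etale with these weights. Hence $V$ has a unique flag $(V_j)$ whose graded pieces $r_j$ have Sen weights $\mathbf h_j$.

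The category of $B_e$-representations is abelian, and $\mathcal R(\alpha,h)$ gives a simple object which depends exactly on $\alpha$ (see \cite{Ber} and \cite[\S10.1]{FF}). An ordering which begins with $j$ gives a subobject of $V\otimes B_e$ whose constituents have valuations $\mathbf v_j$. As the $\mathbf v_j$ are disjoint, the flag $(V_j\otimes B_e)$ splits.

The class of $V_j$ in $H^1(K,\Hom(r_j,V_{j-1}))$ therefore comes from $H^0(K,\Hom(r_j,V_{j-1})\otimes B_{dR}/B_{dR}^+)$. The weights of $\Hom(r_j,r_i)$ are negative for $i<j$, so its tensor product with $B_{dR}^+$ has no cohomology. It follows that, given $V_{j-1}$ and $r_j$, the cocycle defining $V_j$ lies in a fixed vector space of dimension at most
\begin{equation}\label{cocycle}
\sum_{i<j}\bigl(n^2+\dim D_{dR}(\Hom(r_j,r_i))\bigr).
\end{equation}
Here $\dim D_{dR}\le fn^2$, and equality forces both $r_i$ and $r_j$ to be de Rham. Indeed, a representation with integer Sen weights is de Rham exactly when Fontaine's nilpotent operator on $D_{pdR}$ vanishes, and $D_{pdR}$ is a tensor functor \cite{Fon}. Note also that a de Rham successive extension of modules $\mathcal R(\alpha,h)$ is semistable.

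Let $P\subset\GL_N$ be the parabolic of type $(n,\dots,n)$. The pairs consisting of a point of $W$ and a basis adapted to its flag form a closed subspace of $W\times\GL_N$. Choose a component $W'$ which dominates $W$, so that $\dim W'=\dim W+\dim P$. Semistability with fixed weights is a Zariski closed condition \cite{BC}. After removing a proper closed subset of $W'$, each $r_i$ is therefore either semistable everywhere or de Rham nowhere. Let $b$ be the number of indices of the second kind.

The map from $W'$ to the space of $P$-valued representations has fibres of dimension at most $N^2$. A block of the first kind moves in a space of dimension $n^2+\fl(\mathbf h_i)$. Any block moves in a space of dimension at most $n^2(f+2)$, by the Euler characteristic formula. At least $b(d-1)/2$ pairs $i<j$ contain an index of the second kind. Bounding the successive fibres by \eqref{cocycle}, we get
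\[\dim W\le N^2+\fl(\mathbf h)+b\Bigl(n^2(f+1)-\frac{d-1}2\Bigr).\]
This proves the inequality. In the case of equality we have $b=0$. Then $V\otimes B_e=\bigoplus r_i\otimes B_e$ is semistable at a Zariski dense set of points, and hence at all points.
\end{proof}

\section{Coherent cohomology and patching}\label{patch}
\subsection{Unitary Shimura varieties}
In this section $\Pi$ is a representation of $\GL_N(\A_F)$, prepared at some prime, and we put $r=r(\Pi)$ and $l=l(\Pi)$. Let $G$ be the restriction of scalars to $\Q$ of the quasi-split unitary group in $N$ variables for $F/F^+$. It has a Shimura datum of abelian type.

Let $S$ be a finite set of places of $F^+$, all split in $F$, containing those above $p$ and those where $\Pi$ ramifies. We identify each $v\in S$ with a chosen place of $F$ above it. Fix a neat level $K=K_SK^S$ with $K^S$ hyperspecial and $\Pi_S^{K_S}\neq0$. At $p$ we take the group $K_{p,1,0}$ of \cite{BP}, which is contained in an Iwahori subgroup. Let $\mathcal H_S$ be the Hecke algebra of $K_S$.

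We use the notation of \cite[\S1]{BP}, except that we write $|w|$ for the length of $w\in{}^MW$. Thus $R\Gamma(\kappa)$ and $R\Gamma(\kappa,\cusp)$ denote the cohomology of $\mathcal V_\kappa$ and $\mathcal V_\kappa(-D)$ on a toroidal compactification. The monoid $T^+\subset T(\Q_p)$ acts by Hecke operators, and $U\in T^+$ is a fixed strictly positive element. Let $\widehat T$ be the space of continuous characters of $T(\Q_p)$, and put $\kappa_w(\lambda)=-w_{0,M}w(\lambda+\rho)-\rho$.

\begin{lemma}\label{aut}
There are a weight $\kappa$ and an integer $i_0$ such that the generalised eigenspaces for $\Pi$ satisfy
\[H^i(\kappa,\cusp)_\Pi\xrightarrow{\sim}H^i(\kappa)_\Pi\cong(\Pi_S^{K_S})^{\oplus\binom l{i_0-i}}.\]
If $\Pi$ is regular of weight $\lambda$, we can take $(\kappa,i_0)=(\kappa_w(\lambda),|w|)$ for any $w\in{}^MW$.
\end{lemma}
\begin{proof}
By \cite{Su}, $H^i(\kappa)$ is computed by automorphic forms. By \cite{Mok} and the Jacquet--Shalika theorem, the eigensystem of $\Pi$ is not Eisenstein, and each member of its packet occurs once in the cuspidal spectrum. The packets at infinity consist of non-degenerate limits of discrete series.

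Distribute the exponents $a_{\tau,i}$ between the two factors of the maximal compact subgroup, separating each repeated pair. This determines $\kappa$. By \cite[Theorem 3.4]{Har}, the members with cohomology in weight $\kappa$ correspond to the $2^l$ ways of ordering the repeated pairs. Each contributes a line in one degree, and reversing one pair changes the degree by one. Finally, cuspidal classes lift to $H^i(\kappa,\cusp)$ \cite{Har}, and Serre duality shows that the two eigenspaces have the same dimension.
\end{proof}

Fix this $\kappa$, and define $\lambda_w$ by $\kappa_w(\lambda_w)=\kappa$. We need the following results of Boxer and Pilloni \cite[\S\S5--6]{BP}, in their $+$ theory.

\begin{theorem}\label{HC}
There are finite slope complexes $R\Gamma_w(\kappa)$ and $R\Gamma_{w,an}(\lambda)$, and cuspidal variants. The second is defined for $p$-adic weights $\lambda$ and over affinoids in weight space. They have the following properties.
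\begin{enumerate}
\item $R\Gamma(\kappa)$ has a decreasing filtration by cohomology with supports, whose $a$th graded piece has finite slope part $\bigoplus_{|w|=a}R\Gamma_w(\kappa)$. The same holds for cuspidal cohomology.
\item The cuspidal complexes lie in degrees $\le|w|$, and the others in degrees $\ge|w|$.
\item There are maps $R\Gamma_w(\kappa_w(\lambda))\to R\Gamma_{w,an}(\lambda)$, and cuspidal variants, which multiply the eigencharacters of $T^+$ by $\lambda$. The non-cuspidal map is injective in degree $|w|$.
\item Fix a bound on the slopes in $R\Gamma_{w,an}$. If $\lambda$ is dominant and sufficiently regular, then (1) and (3) identify the corresponding parts of $R\Gamma(\kappa_w(\lambda))$ and $R\Gamma_{w,an}(\lambda)$, and likewise for cuspidal cohomology.
\end{enumerate}
\end{theorem}
The injectivity in (3) follows from (2) and their locally analytic BGG spectral sequence.

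\subsection{Lattices}
We also need the shape of these constructions. Each complex in Theorem \ref{HC} is the finite slope part of a complex
\[R\Gamma(\dd)=R\Gamma_{\mathcal U\cap\mathcal Z}(\mathcal U,\mathcal F)\quad\text{or}\quad R\Gamma_{\mathcal U\cap\mathcal Z}(\mathcal U,\mathcal F(-D)).\]
In the datum $\dd$, the open set $\mathcal U$ and the closed set $\mathcal Z$ are preimages under the Hodge--Tate period map $\pi_{HT}$. The sheaf $\mathcal F$ is $\mathcal V_\kappa$ or a locally projective Banach sheaf $\mathcal V^{an}_\lambda$. These objects are defined compatibly at all tame levels.

The Hecke operators at $S$ and the comparison maps are built from the following \emph{elementary maps}: restriction, enlargement of supports, maps of coefficient sheaves, translation by $G(F_S^+)$, and pullback and trace under change of $K_S$. Call $\dd$ quasi-compact if $\mathcal U$ and $\mathcal U\setminus\mathcal Z$ are. Then $R\Gamma(\dd)$ is computed by a Banach \v{C}ech complex. For the data defining $R\Gamma_w$ and $R\Gamma_{w,an}$, a power of $U$ factors by elementary maps through a quasi-compact datum, on which it is compact.

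We work over $\C_p$. Let $\mathbf G$ be the group of finite adelic points of $G$ away from $S$. Let $\mathscr D$ be the bounded below derived category of smooth $p$-power torsion $\OO_{\C_p}[\mathbf G]$-modules, taken up to isogeny. Over a disc in weight space we use its ring of power-bounded functions as coefficients.

\begin{lemma}\label{lattice}
There are inductive systems $\mathbf C(\dd)=(\mathbf C_e(\dd))_{e\ge0}$ in $\mathscr D$ with the following properties.
\begin{enumerate}
\item The elementary maps, the relations between them, and the exact triangles of cohomology with supports all lift to the $\mathbf C(\dd)$.
\item If $\dd$ is quasi-compact, the system $R\varprojlim_jR\Gamma(K^S,R\Hom(\Z/p^j,\mathbf C_e(\dd)))$ is isomorphic, up to isogeny, to a lattice in the \v{C}ech complex of $\dd$.
\item Let $\mathcal W_\lambda$ be the local system attached to a dominant weight $\lambda$. The object of $\mathscr D$ defined by the compactly supported cohomology of $\mathcal W_\lambda$ has a filtration with graded pieces $\bigoplus_{|w|=a}\mathbf C(\kappa_w(\lambda),\cusp)[a-d_0]$, where $d_0$ is the dimension of the Shimura variety.
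\end{enumerate}
\end{lemma}
\begin{proof}
We use the pro-Kummer \'etale site \cite{DLLZ}. Let $\mathcal E$ be the logarithmic Faltings extension, so that $\OO\C_{\log}=\varinjlim\mathrm{Sym}^e\mathcal E$. By \cite{RC}, $\OO\C_{\log}$ is the pullback under $\pi_{HT}$ of the equivariant sheaf attached to the functions on the unipotent radical of $P_\mu$, filtered by degree. The sheaves $\mathcal F\widehat\otimes\widehat\OO$ are also pulled back from the flag variety. Choosing $K_p$-stable lattices there gives $\mathbf G$-equivariant lattices $\mathcal F_e^+\subset\mathcal F\widehat\otimes\mathrm{Sym}^e\mathcal E$. Put
\[\mathbf C_e(\dd)=\varinjlim R\Gamma_{\mathcal U\cap\mathcal Z}(\mathcal U_{\text{prok\'et}},\mathcal F_e^+\otimes\Q_p/\Z_p),\]
where the limit is over all levels away from $S$ and all cone decompositions. In the cuspidal case we replace the coefficient sheaf by its extension by zero from the open Shimura variety.

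Refining the cone decomposition changes these complexes by an almost isomorphism. For the extension by zero this holds because fibres over the boundary lie in the boundary. In the other case the coefficients are locally built from $\OO^+/p$, and it follows from purity \cite{DLLZ} and the relative primitive comparison theorem \cite{Sch}; compare the appendix to \cite{PS}. A change of level, with the induced cone decomposition, is finite Kummer \'etale. So it has a trace map and satisfies descent. In particular the derived invariants of $\mathbf C_e(\dd)$ recover the cohomology at finite level. The elementary maps are operations on sheaves which commute with $\mathbf G$, and they preserve the lattices up to a power of $p$ which does not depend on the level away from $S$. This gives (1).

For (2) it suffices to treat a small affinoid $V$ with a toric chart, and we may take $\mathcal F=\OO$. Up to bounded torsion, the cohomology of $\mathrm{Sym}^e\mathcal E^+$ on $V$ is the Koszul cohomology of the partial derivatives on polynomials of degree $\le e$ in $d_0$ variables. The coefficients lie in $\OO^+(V)$, or in the ideal of $D$ in the cuspidal case \cite{DLLZ,LLZ}. By the polynomial Poincar\'e lemma, a power of $p$ times the transition map $e\to e+1$ kills the higher cohomology. This proves (2).

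For (3), take the dual BGG resolution of the algebraic representation defining $\mathcal W_\lambda$. It is an increasing union of finite-dimensional resolutions by $P_\mu$-modules. Its pullback under $\pi_{HT}$ resolves $\mathcal W_\lambda\otimes\widehat\OO$ by the sheaves $\mathcal V_{\kappa_w(\lambda)}\otimes\OO\C_{\log}$, placed in degrees $d_0-|w|$. Now extend by zero and apply the primitive comparison theorem.
\end{proof}

\subsection{The patching functor}\label{functor}
Let $r$ be defined over the integers $\OO$ of a sufficiently large finite extension $E/\Q_p$. A \emph{Taylor--Wiles datum} consists of elements $\gamma_1,\dots,\gamma_g\in G_{F(\zeta_{p^\infty})}$, where $g\ge0$, and an eigenvalue $\alpha_i$ of each $r(\gamma_i)$. Let $a_i$ be its multiplicity and $e_i$ the projector onto its generalised eigenspace.

Choose disjoint sets $Q_m=\{u_{m,1},\dots,u_{m,g}\}$ of split places outside $S$, with norms $\equiv1$ mod $p^{m+1}$ and with $\mathrm{Frob}_{u_{m,i}}\to\gamma_i$ in $G_{F,S}$. Let $K_0(Q_m)\subset K^S$ be parahoric of type $(a_i,N-a_i)$ at $u_{m,i}$. The determinants of the first blocks give a surjection $K_0(Q_m)\to\Delta_m=(\Z/p^m)^g$, with kernel $K_1(Q_m)$. Put
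\[Z=\bigotimes_i\OO[X_1^{\pm1},\dots,X_N^{\pm1}]^{S_N}\subset Z'=\bigotimes_i\OO[X_1^{\pm1},\dots,X_N^{\pm1}]^{S_{a_i}\times S_{N-a_i}}.\]
As in \cite[\S3]{Tho}, $Z'[\Delta_m]$ acts on $K_1(Q_m)$-invariants, compatibly with its action on Jacquet modules. Let $f_{i,1},f_{i,2}\in Z'[X]$ be the characteristic polynomials of the two blocks, in the normalisation of $\rec$. Let $\rr$ be the product of their resultants.

Fix a non-principal ultrafilter $\mathfrak F$ on the set of indices $m$. For a Banach space $V$ with unit ball $V^+$, put ${}^*V=(\varprojlim_j\prod_{\mathfrak F}V^+/p^j)[1/p]$. Then $k={}^*\C_p$ is a complete algebraically closed field. Put $S_\infty=k[[y_1,\dots,y_g]]$. Let $B$ run over the rings $S_\infty/(y)^s$, and put $B^+=\Z_p[y]/(y)^s$. For large $m$, let $K_0(Q_m)$ act on $B^+/p^j$ by sending the generators of $\Delta_m$ to the $(1+y_i)^{-1}$. For a complex of injectives $\mathbf I$ in $\mathscr D$ define
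\[\PP_B(\mathbf I)=\Bigl(\varprojlim_j\prod_{\mathfrak F}\bigl(\mathbf I[p^j]\otimes B^+/p^j\bigr)^{K_0(Q_m)}\Bigr)[1/p,1/\rr].\]
This is an exact functor to complexes of flat $B$-modules, compatible with change of $B$. Put $\PP_B(\dd)=\varinjlim_e\PP_B(\mathbf C_e(\dd))$, and write $H^i_B$ for its cohomology.

Let $\TT_m$ be the spherical Hecke algebra over $\OO$ away from $S\cup Q_m$. Let $\TT$ be the $\overline{\Q}_p$-algebra generated by $\prod_m\TT_m$, by $Z'$, by the $y_i$, and by the Bernstein centres at the places of $S$ prime to $p$. It acts on every $\PP_B(\dd)$. Let $x$ be the character of $\TT$ given by $\Pi$, by $y_i=0$, and by the factorisations of the characteristic polynomials of the $r(\gamma_i)$ in which $f_{i,1}=(X-\alpha_i)^{a_i}$.

\begin{lemma}\label{finite}
\begin{enumerate}
\item Let $z$ be a finite slope character of $\TT[T^+]$ with $z(\rr)\ne0$ and $z(y_i)=0$. The generalised eigenspace for $z$ defines a direct summand $\PP_B(\dd)_z$, functorial in $\dd$. It is a perfect complex over $B$, whose derived reduction to $k$ is the corresponding generalised eigenspace in $R\Gamma(\dd)^{fs}\otimes k$. For $R\Gamma(\kappa)$ and $R\Gamma(\kappa,\cusp)$ the same holds without $T^+$.
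\item Over a disc in weight space, fix a character $z$ at the centre. On a sufficiently small disc $\Omega$ over $k$, the patched family has a direct summand which is perfect over $B\otimes\OO(\Omega)$ and whose fibre at the centre is $\PP_B(\dd)_z$.
\item Parts (2)--(4) of Theorem \ref{HC} hold for the complexes $\PP_B(\dd)_z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Modulo $p^m$, the Iwahori--Hecke algebra at $u_{m,i}$ is the group algebra of $\Z^N\rtimes S_N$. Let $Y$ be a $k[\Z^N\rtimes S_N]$-module. Where the resultant is invertible, the stabilisers of points of $\mathbb G_m^N$ in $S_N$ and in $S_a\times S_{N-a}$ coincide. Hence $Z'[1/\rr]$ is \'etale over $Z$, and
\begin{equation}\label{old}
Y^{S_N}\otimes_ZZ'[1/\rr]\xrightarrow{\sim}Y^{S_a\times S_{N-a}}[1/\rr].
\end{equation}
Apply this to the terms of the patched complex at Iwahori level. For quasi-compact $\dd$, Lemma \ref{lattice}(2) then gives
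\[\PP_k(\dd)={}^*R\Gamma(\dd)\otimes_ZZ'[1/\rr].\]
The slope decompositions of the \v{C}ech complex induce slope decompositions of its ultrapower, with the same finite part up to extension of scalars. This proves (1) for $B=k$ and quasi-compact $\dd$. The other $\dd$ are handled by the factorisation of a power of $U$ and by long exact sequences.

To pass to general $B$, fix an operator $h$. The modules which are direct sums of a part on which $h$ is nilpotent and a part on which it is bijective are stable under kernels, cokernels and extensions. So such a decomposition of the cohomology lifts from $k$ to $B$, and it splits the complex. We apply this to a polynomial in $U$, and then to finitely many other operators. A complex over $B$ with perfect reduction is perfect. This proves (1).

For (2), let $R$ be the affinoid algebra of the disc. Taking limits of power series coefficients gives a map ${}^*R\to\OO(\Omega)$ for each strictly smaller disc $\Omega$. We base change along this map, which does not alter the fibres at points of $\Omega$. After shrinking $\Omega$, a slope decomposition exists and the characteristic polynomials of finitely many operators factor as they do at the centre. The argument for (1) now applies.

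Part (3) concerns the amplitude of certain complexes and of the cones of certain maps between them. It follows from (1), Lemma \ref{lattice}(1) and Nakayama's lemma.
\end{proof}

\subsection{Interpolation}
Let $\eta$ be a multiple of $2\rho$, so divisible that $s\mapsto\lambda_w+s\eta$ extends to a map from the unit disc to weight space. Let $\Lambda$ be the countable set of dominant weights $\lambda_w+s\eta$, with $s\in\Z$ and $w\in{}^MW$.

Let $t=(t_1,\dots,t_b)$ be a tuple of elements of $\TT$, and let $\phi$ be a germ of an analytic function on $\A^b\times\widehat T$. We write $\phi(t,\lambda)$ for the result of evaluating $\phi$ on the operators $t$ and on the action of $T^+$ twisted by $\lambda$. It is defined by Taylor expansion on a generalised eigenspace. We write $\delta_z$ for $z|_{T^+}$.

\begin{proposition}\label{interp}
Let $\delta$ be a finite slope eigencharacter of $T^+$ on $\Pi_p^{K_p}$. For each $w$, let $\phi_w$ be analytic near $(x(t),\delta\lambda_w)$. Suppose that $\phi_w(t,\lambda)$ kills the image of
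\[H_B^{|w|}(\kappa_w(\lambda),\cusp)_z\to H_B^{|w|}(\kappa_w(\lambda))_z\]
whenever $\lambda\in\Lambda$ is sufficiently regular and $(z(t),\delta_z\lambda)$ is sufficiently close to $(x(t),\delta\lambda_w)$. Then $\prod_w\phi_w(t,\lambda_w)$ kills $H_B^{i_0}(\kappa)_{x,\delta}$.
\end{proposition}
\begin{proof}
Fix $w$ and put $a=|w|$. Let $P_c\to P$ be the summands at $(x,\delta\lambda_w)$ of the cuspidal and non-cuspidal patched families, over a small disc $\Omega$ about $\lambda_w$. By Lemma \ref{finite} we may take them to be complexes of finite free modules, in degrees $\le a$ and $\ge a$ respectively. The operators generate a finite $\OO(\Omega)$-algebra, so $\phi_w$ acts on $H^a(P_c)$ once $\Omega$ is small.

For $c\in H^a(P_c)$, the image of $\phi_wc$ in $H^a(P)\subset P^a$ vanishes at infinitely many points of $\Omega$, by classicality and our hypothesis. So it is zero. The group $H^a(P_c)$ surjects onto $H^a$ of the central fibre. Using the injectivity in Theorem \ref{HC}(3), we deduce that $\phi_w(t,\lambda_w)$ kills the map from cuspidal to non-cuspidal cohomology on the $(x,\delta)$-part of the patched $H^a_w(\kappa)$.

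Now take $a=i_0$, and consider the filtration of Theorem \ref{HC}(1) on $(x,\delta)$-parts. By Lemma \ref{aut} and Nakayama's lemma, any class in $H_B^a(\kappa)$ comes from $H_B^a(\kappa,\cusp)$. By the vanishing statement, it then lifts to $H^a_B(\mathrm{Fil}^a,\cusp)$, and the non-cuspidal map $H_B^a(\mathrm{Fil}^a)\to H_B^a(\mathrm{gr}^a)$ is injective. The product of the $\phi_w$ kills the image of the lift in $H_B^a(\mathrm{gr}^a)$, so it kills the class.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ss}]
By \S\ref{BC} we may assume that $\pi=\Pi$ is prepared at $p$ and that $v\in S$. Take $g=0$. For $\sigma\in W_{F_v}$ there is an element $z_\sigma$ of the Bernstein centre which acts on each irreducible representation by the trace of $\sigma$ on its parameter \cite[Proposition 3.11]{Che}. Choose split places $u_m$ with $\mathrm{Frob}_{u_m}\to\sigma$ in $G_{F,S}$, and put $t=(T_{u_m})_m-z_\sigma$.

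Interior cohomology is represented by the discrete spectrum \cite{Har}. In regular weight $t$ kills it, by \cite{Mok} and \cite{Car}. So $x(t)=0$ by Proposition \ref{interp}.
\end{proof}

\subsection{Regular weights}\label{regular}
From now on we assume that $r$ is irreducible. Fix $\sigma_1,\dots,\sigma_{N^2}\in G_F$ whose images under $r$ form a basis of $M_N$.

By an eigensystem \emph{of level $m$ and weight $\lambda$} we mean one which occurs in the compactly supported cohomology of $\mathcal W_\lambda$, in characteristic zero, at level $K_SK_1(Q_m)$. By \cite{Fra,Mok,HLTT,Var} it has a semisimple Galois representation $r'$, unramified outside $S\cup Q_m$, with $r'^c\cong r'^\vee(1-N)$. Call it \emph{good} if $r'$ is congruent to $r$ and the $r'(\sigma_i)$ form a basis. A good eigensystem comes from a regular cuspidal representation of $\GL_N$, so it satisfies \eqref{lgc} at all places.

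Enumerate $\Lambda$. Consider the eigensystem of $\Pi$, together with those of level $m$ in the first $m$ weights whose Galois representations are congruent to $r$. Let $\mathbb T_m$ be the $\OO$-algebra of functions on this finite set generated by the Hecke operators at split places outside $S\cup Q_m$. By the Chebotarev theorem it carries a continuous determinant of $G_{F,S\cup Q_m}$. Put $\mathbf T=\prod_m\mathbb T_m$. Its elements lift to $\prod_m\TT_m$.

Take an operator which is $1$ on the eigensystems congruent to $r$ and $0$ on the others, and multiply it by a lift of $\det(\tr\sigma_i\sigma_j)$. We obtain $\vartheta\in\TT$, with $x(\vartheta)\neq0$, whose $m$th component is non-zero exactly on the good eigensystems of level $m$ in the first $m$ weights.

Say that $h\in\TT[T^+]$ is \emph{null in weight $\lambda$} if, for all large $m$, its $m$th component vanishes on all good eigensystems of level $m$ and weight $\lambda$. Patched classes need not lift to characteristic zero at level $m$. The next lemma uses traces to get round this.

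\begin{lemma}\label{trace}
Suppose that $z$ occurs in $H^{|w|}_k(\kappa_w(\lambda),\cusp)$, with $\lambda\in\Lambda$ and $z(\vartheta)\ne0$. Suppose that $\delta_z$ has finite slope and that the associated Satake parameters at each $v|p$ are distinct. Then $\TT[T^+]$ acts on all the modules $H_B^{|w|}(\kappa_w(\lambda))_z$ through one homomorphism $z_\infty:\TT[T^+]\to S_\infty$. If $h$ is null in weight $\lambda$, then $z_\infty(h)=0$.
\end{lemma}
\begin{proof}
By the Hodge--Tate decomposition \cite{LLZ}, the eigensystem underlying $z$ occurs in compactly supported cohomology. So it is good, and Lemma \ref{aut} applies to it. Thus $H_B^{|w|}(\kappa_w(\lambda))_z$ is free over $B$ and equals its cuspidal variant. As $\delta_z$ has multiplicity one, its reduction is irreducible under the prime-to-$p$ part of $\mathcal H_S$. Operators which commute with that algebra are therefore scalars. This defines $z_\infty$.

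Replacing $h$ by $\vartheta h$, we may assume that $h$ vanishes on all eigensystems of level $m$ and weight $\lambda$, for large $m$. Let $L_m$ be a bounded complex of finite free $\OO_{\C_p}[\Delta_m]$-modules which computes the compactly supported cohomology of level $m$. Every multiple of $h$ has supertrace zero on $L_m$, since this can be checked at the characters of $\Delta_m$.

Apply the operation $(\varprojlim_j\prod_{\mathfrak F}(-)\otimes_{\Z_p[\Delta_m]}B^+/p^j)[1/p]$ to $L_m$, to its dual, and to $\End(L_m)$. We get bounded complexes $L$, $L'$ and $L''$ of flat $B$-modules. The supertraces give a map $H^0(L'')\to B$ which kills the multiples of $h$. On the finite rank operators, which come from $L\otimes_BL'$, it is the usual supertrace.

Apply \eqref{old} to the regular representation. It shows that, modulo $p^m$ and the augmentation ideal of $\Delta_m$, a fixed power of $p\rr$ factors through a fixed number of copies of the complex of level $K$. That complex has finite rank independent of $m$. So a power of $\rr$ kills the cohomology of the cone of $L\otimes_BL'\to L''$, first for $B=k$ and then, by d\'evissage, for every $B$. In particular a power of $\rr$ is homotopic in $L''$ to an operator of finite rank.

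It follows that $L[1/\rr]$ is a perfect direct summand of $L$, and that for large $c$ the supertrace of any $h'\rr^c$ can be computed on it. The projector onto $L_z$ is given by an element of $B\otimes\TT[T^+]$. Hence $h^j$ has supertrace zero on $L_z$ for all $j\ge1$.

By Lemma \ref{lattice}(3), $L_z$ is a free module placed in degree $d_0$, and our module is a subquotient of it. Its rank $b$ does not depend on $B$. The Cayley--Hamilton theorem gives $z_\infty(h)^b=0$ in every $B$. So $z_\infty(h)=0$.
\end{proof}

If $\vartheta$ is among the operators $t$, then the characters $z$ in Proposition \ref{interp} satisfy the hypotheses of Lemma \ref{trace}. Indeed, $\delta_z\lambda$ has bounded slope and $\lambda$ is very regular, so the Satake parameters have widely separated valuations.

\section{Proof of Theorem \ref{main}}\label{end}
Let $\pi$ be prepared at $\ell$ and satisfy (Irr). Choose a prime $d>2n^2([F:\Q]+1)+1$, and let $\Pi$ be given by Lemma \ref{ind}(2) with $K=K_0$. For $v|p$, let $\mathbf h_i$ be the Sen weights of $r(\pi)_v\otimes\theta_{v,i}$, and let $\mathbf v_i$ be the valuations of the Frobenius eigenvalues on the $i$th summand of $\rec(\Pi_v)$. We arrange that these satisfy the conditions of \S\ref{types}; the condition on sums is class field theory for the determinant. We also arrange that, for $v|\ell$, no ratio of eigenvalues from different summands lies in $q_v^{\Z}$. This excludes only finitely many ratios $\chi_{v,i}/\chi_{v,j}$, since these are unitary.

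We use the notation of Section \ref{patch}, so $N=nd$, $r=r(\Pi)$ and $l=d\,l(\pi)$. We put the places above $\ell$ in $S$, with Iwahori level if $\ell\ne p$.

\subsection{Selmer groups}
We can choose the Taylor--Wiles datum so that
\begin{equation}\label{TW}
H^1(G_{F^+,S},\ad r(1))\to E^g,\qquad c\mapsto(\tr e_ic(\gamma_i))_i,
\end{equation}
is injective. The argument is that of \cite{Tho}, which we recall. The constituents of the restriction of $r$ to an open normal subgroup are conjugate, so none is the Tate twist of another. Hence no open subgroup fixes a non-zero vector of the semisimple representation $\ad r(1)$. Let $F_\infty$ be the extension of $F(\zeta_{p^\infty})$ cut out by $\ad r$. Lie algebra cohomology shows that $H^1(F_\infty/F^+,\ad r(1))=0$. So a non-zero class $c$ has $c(\sigma)\neq0$ for some $\sigma\in G_{F_\infty}$.

By (Irr), the semisimple elements of $r(G_{F(\zeta_{p^\infty})})$ span $M_N$. One of them, say $r(\gamma)$, therefore has an eigenprojector $e$ with $\tr ec(\sigma)\ne0$. Then $\gamma$ or $\sigma\gamma$ detects $c$. Repeating this gives \eqref{TW}.

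Fix a stable lattice $\ad^+\subset\ad r$, and put
\[\mathbf H^1=k\otimes_\OO\varprojlim_j\prod_{\mathfrak F}H^1(G_{F^+,S\cup Q_m},\ad^+/p^j).\]
The analogous local group at $(u_{m,i})_m$ is an extension of the ramified part $(\ad r)^{\gamma_i}$ by the unramified part $(\ad r)_{\gamma_i}$. Given subspaces $\mathcal L_v\subset H^1(F_v,\ad r)$ for $v\in S$, let $\mathbf H^1_{\mathcal L}$ consist of the classes which lie in $\mathcal L_v$ at $v$ and whose $i$th ramified part is a multiple of $e_i$.

The finite groups involved have order bounded independently of $m$, so Poitou--Tate duality passes to the limit. The dual Selmer group is contained in the kernel of \eqref{TW}, so it vanishes. We have $H^0(F^+,\ad r)=0$, and each complex conjugation has at least $\binom N2$ independent invariants on $\ad r$. The Greenberg--Wiles formula therefore gives
\begin{equation}\label{GW}
\dim\mathbf H^1_{\mathcal L}\le g+\sum_{v\in S}\bigl(\dim\mathcal L_v-h^0(F_v,\ad r)\bigr)-[F^+:\Q]\tbinom N2.
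\end{equation}

\subsection{The patched Hecke algebra}
Put $M=\varprojlim_BH_B^{i_0}(\kappa)_x$.

\begin{lemma}\label{ring}
The module $M$ is free over $A=S_\infty/J$, for a proper ideal $J$ generated by at most $l$ elements, and $A\otimes\mathcal H_S\to\End_A(M)$ is surjective. In particular $\TT$ acts through a homomorphism to $A$.
\end{lemma}
\begin{proof}
Let $b=\dim\Pi_S^{K_S}$. By Lemmas \ref{aut} and \ref{finite}, a minimal model of $\PP_B(\kappa)_x$ ends with $B^{lb}\to B^b$ in degrees $i_0-1$ and $i_0$. Thus $M\otimes k=\Pi_S^{K_S}$ is an irreducible $\mathcal H_S$-module. Matrix units lift to the image of $S_\infty\otimes\mathcal H_S$ in $\End(M)$, so $M\cong(S_\infty/J)^b$. The presentation shows that the image of $J$ in each $B$ needs at most $l$ generators. By the Artin--Rees lemma, so does $J$.
\end{proof}

Let $A_0$ be the quotient of $A$ by a minimal prime. Then
\begin{equation}\label{dimA}
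\dim A_0\ge g-l,\qquad A_0\text{ has excess at most }l.
\end{equation}
By Proposition \ref{interp} and Lemma \ref{trace}, an element of $\TT$ which is null in every weight of $\Lambda$ maps to zero in $A_0$. We therefore get a map $\mathbf T\to A_0$, and so a determinant of $\prod_mG_F$ with values in $A_0$. It is residually irreducible, so it comes from a representation $r_0$ over $A_0$. For the same reason,
\begin{equation}\label{bernstein}
\tr r_0(\sigma)=z_\sigma\qquad(\sigma\in W_{F_v},\ v\in S,\ v\nmid p).
\end{equation}

\begin{lemma}\label{tangent}
The derivative of $r_0$ along a tangent vector of $A_0$ defines a class in $\mathbf H^1$. Its $i$th ramified part is $\dot y_ie_i$, where $\dot y_i$ is the derivative of $y_i$. In particular the tangent vector is determined by these ramified parts.
\end{lemma}
\begin{proof}
Let $\mathfrak q_m\subset\mathbb T_m$ be the prime of $\Pi$. Its number of generators is bounded \cite[\S2]{NT}, so the tangent vector gives an element of
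\[k\otimes\varprojlim_j\prod_{\mathfrak F}\Hom(\mathfrak q_m/\mathfrak q_m^2,\OO/p^j).\]
Since $r$ is irreducible, first order deformations of its determinant modulo $p^j$ correspond to classes in $H^1(G_{F,S\cup Q_m},\ad^+/p^j)$, up to torsion bounded independently of $j$ and $m$ \cite[\S2]{NT}. Conjugate self-duality makes the limit class invariant under $\mathrm{Gal}(F/F^+)$. So it lies in $\mathbf H^1$.

Now consider a good eigensystem of level $m$, with Galois representation $r'$. Its component at $u_{m,i}$ is generic, and its Jacquet module for the partition $(a_i,N-a_i)$ has a constituent which is spherical up to a twist of the first factor. So its segments have length at most two, and a segment of length two has one member in each block. Let $\Phi$ be the image under $r'$ of a Frobenius lift. Let $\tau$ be a generator of tame inertia corresponding to the chosen generator of $\Z/p^m$. Then \eqref{lgc} gives
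\[f_{i,1}(\Phi)^N\bigl(r'(\tau)-1\bigr)f_{i,1}(\Phi)^N=0,\qquad f_{i,2}(\Phi)^N\bigl(r'(\tau)-1-y_i\bigr)f_{i,2}(\Phi)^N=0.\]
Taking traces against the $r'(\sigma_j)$ gives null elements of $\TT$, so the same relations hold for $r_0$. The ramified part of our class commutes with $r(\gamma_i)$. The two relations say that it is $0$ on the kernel of $e_i$ and $\dot y_i$ on the image.
\end{proof}

\subsection{The local condition at $p$}
Let $H$ be the free profinite product of the groups $G_{F_v}$, $v\in S$, and of a free group on the $\sigma_i$. It is topologically finitely generated. Let $R$ be the pseudodeformation ring of the reduction of $r|_H$. We have maps $R\to\mathbf T\to A_0$.

Since $r|_H$ is irreducible, a small neighbourhood $\mathcal N$ of its point in the generic fibre of $R$ carries a family of framed representations of $H$. We may assume that $r_0|_H$ is pulled back from this family. For $v\in S$ we obtain maps from $\mathcal N$, and so from $\Spec A_0$, to the rigid space $\mathfrak X_v$ of lifts of the reduction of $r_v$.

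Adjoin $N^2$ formal variables to $A_0$ for each $v\in S$, and use them to conjugate $r_0|_{G_{F_v}}$. Call the resulting ring $A_0^\square$. Let $\B_v$ be the closure of the image of $\Spec A_0^\square$ in the spectrum of the completed local ring of $\mathfrak X_{v,k}$ at $r_v$. For $v\nmid p$ we have $\dim\B_v\le N^2$ \cite[\S1.3]{BLGGT}.

\begin{lemma}\label{atp}
Let $v|p$, and let $\mathbf h^v$ be the Sen weights of $r_v$. Then $\dim\B_v\le N^2+\fl(\mathbf h^v)$. If equality holds, then $\B_v$ is a branch of the semistable lifting space. In that case the Frobenius eigenvalues of $r_0|_{G_{F_v}}$ are the Satake parameters at $v$ of $M\otimes_AA_0$.
\end{lemma}
\begin{proof}
Let $\mathcal Y\subset\mathfrak X_v\times\widehat T_v$ be the Zariski closure of the following set of pairs. The first member is a crystalline representation of regular weight $\lambda$, whose Frobenius eigenvalues have no ratio $1$ or $q_v$. The second is $\delta'\lambda$, where $\delta'$ is the unramified character corresponding to a non-critical refinement. As usual, the parameter of the triangulation is obtained from $\delta'\lambda$ by a fixed automorphism of $\widehat T_v$ \cite{BHS}. By \cite[Theorem 6.3.13]{KPX}, every point of $\mathcal Y$ is trianguline, with that parameter up to algebraic characters. The Sen weights of a point are determined by its character.

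Let $t$ consist of $\vartheta$ and of lifts of generators of the maximal ideal of $R$. We first check that functions vanishing on the preimage of $\mathcal Y$ in $\mathcal N\times\widehat T$ satisfy the hypothesis of Proposition \ref{interp}. Let $z$ and $\lambda$ be as there. Over the irreducible locus of $\Spec R[1/p]$, consider the pairs consisting of a point which is semistable at $v$ of weight $\lambda$ and an unramified character giving an ordering of its Frobenius eigenvalues. By \cite{WE} they form a Zariski closed set $V$, which we give the reduced structure.

Every good finite slope eigensystem of weight $\lambda$ lies on $V$. So the equations of $V$, multiplied by $U$, are null in weight $\lambda$. By Lemma \ref{trace}, $z_\infty$ is an $S_\infty$-point of $V$. Near $z$ the valuations of the eigenvalues are constant. As $\lambda$ is very regular and $\delta_z\lambda$ has bounded slope, the nearby points of $V$ are crystalline, and their refinements are non-critical by weak admissibility. Thus the germ of $V$ at $z$ maps to $\mathcal Y$, as required.

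Each ordering $o$ of the $d$ factors of $\Pi_v$ gives an eigencharacter $\delta_o$ on $\Pi_p^{K_p}$, after choosing refinements within the factors and at the other places above $p$. Its generalised eigenspace is a non-zero direct summand of the free $A$-module $M$. So there is a local domain $A_1$, finite over $A_0$ and containing it, over which each $\delta_o$ lifts to an unramified eigencharacter $\tilde\delta_o$ of $M\otimes A_1$. Since $A_1$ is a domain, Proposition \ref{interp} shows that $(r_0|_{G_{F_v}},\tilde\delta_o\lambda_{w(o)})$ lies on $\mathcal Y$ for some $w(o)$.

Consider the rigid space of tuples $(r',(\delta'_o)_o)$, where the $\delta'_o$ are unramified characters of $T_v$ and $(r',\delta'_o\lambda_{w(o)})\in\mathcal Y$ for all $o$. Restrict to a small affinoid neighbourhood of $(r_v,(\delta_o)_o)$. Its points are well refined. It is quasi-finite over $\mathfrak X_v$, since the constituents of $r'\otimes B_e$ determine each $\delta_o'$ up to order. As $\mathcal Y$ is stable under conjugation near the identity, $\Spec A_1^\square$ maps to one of its irreducible components. Apply Proposition \ref{dimp} to that component.
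\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Proposition \ref{key}]
Let $g'$ be the dimension of the relative tangent space of $\Spec A_0^\square$ over $\prod_v\B_v$. A relative tangent vector gives a class which is trivial at all $v\in S$, and it is determined by this class up to $\bigoplus_vH^0(F_v,\ad r)$. So Lemma \ref{tangent} and \eqref{GW}, with $\mathcal L_v=0$, give $g'\le g-[F^+:\Q]\binom N2$.

We have a closed immersion of $\Spec A_0^\square$ into the integral scheme $\prod_v\B_v\times\widehat{\A}^{g'}$, where products are completed. Since $\sum_{v|p}\fl(\mathbf h^v)=[F^+:\Q]\binom N2-l$, Lemma \ref{atp} and \eqref{dimA} give
\[N^2|S|+g-l\le\dim A_0^\square\le\sum_v\dim\B_v+g'\le N^2|S|+g-l.\]
So equality holds throughout, and
\[\Spec A_0^\square\cong\prod_{v\in S}\B_v\times\widehat{\A}^{g'}.\]
In particular each $\B_v$ has the largest possible dimension, and has excess at most $l$.

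For $v|p$, Lemma \ref{atp} now shows that $r_v=\bigoplus_ir(\pi)_v\otimes\theta_{v,i}$ is semistable, with the Frobenius eigenvalues of $\rec(\Pi_v)$. The eigenvalues of the $\theta_{v,i}$ have distinct valuations, so their formal sum is not a zero divisor in $\Z[\overline{\Q}_p^\times]$. Cancelling it proves (1).

Now let $v|\ell$. If $\ell\neq p$, then $\B_v$ is a branch of $\X_N$ at $\WD(r_v)$. If $\ell=p$, the semistable lifting space is formally smooth over the stack of Weil--Deligne representations \cite[\S\S3.2--3.3]{Kis}. So $\B_v$ corresponds to a branch of $\X_N$ with the same excess.

We claim that this branch is stationary. By Lemma \ref{ring}, the fibre of $M$ at a geometric generic point of $A_0$ gives an irreducible representation $\Pi'_v$ of $\GL_N(F_v)$. The finite Iwahori--Hecke algebra is semisimple, so it acts in the same way on the Iwahori invariants of $\Pi_v'$ and of $\Pi_v$. This action detects whether a representation is generic. For a generic representation it also determines the lengths of the segments, since it is induced from the sign character of the corresponding parabolic subalgebra. So the Satake parameters of $\Pi'_v$ and $\Pi_v$ have the same value of $\mu$. They are the Frobenius eigenvalues at the generic and closed points of the branch, by \eqref{bernstein} or Lemma \ref{atp}. This proves the claim.

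Finally, $\WD(r_v)$ is a sum of $d$ unramified twists of $\WD(r(\pi)_v)$, and no ratio of eigenvalues from different summands lies in $q_v^\Z$. So $\GL_N\times\X_n^d\to\X_N$ is smooth at this point. Our branch therefore corresponds to a product of $d$ stationary branches of $\X_n$. Their excesses add up to at most $d\,l(\pi)$, so one of them has excess at most $l(\pi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Parts (1) and (2) now follow from Lemma \ref{reduction}. Restriction is injective on Selmer groups, so for part (3) we may assume that $\pi$ is prepared at $p$. Take $\Pi$ and $r=r(\Pi)$ as above. Then $\ad r(\pi)$ is a direct summand of $\ad r$, so it suffices to treat $r$.

By part (2) applied to $\Pi$, each $\WD(r_v)$ is generic. So $H^1_f(F_v,\ad r)$ equals $H^1(F_v,\ad r)$ for $v\nmid p$, and equals $H^1_g(F_v,\ad r)$ for $v|p$ \cite[\S1.2]{All}. Take $\mathcal L_v=H^1_f(F_v,\ad r)$. Then \eqref{GW} gives $\dim\mathbf H^1_{\mathcal L}\le g-l$.

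The $\B_v$ are semistable for $v|p$, so $\mathbf H^1_{\mathcal L}$ contains the tangent space of $A_0$. That space has dimension at least $g-l$, so the two are equal. By Lemma \ref{tangent}, a class in it whose ramified parts vanish is zero. These classes form $H^1_f(F^+,\ad r)\otimes k$, which is therefore zero.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AHTW} L. A'Campo, B. Hevesi, J. Thorne, D. Whitmore, \emph{Local-global compatibility of automorphic Galois representations over CM fields at $p$}, arXiv:2607.11763; \emph{Adjoint Bloch--Kato Selmer groups of regular algebraic automorphic Galois representations}, arXiv:2607.11769.
\bibitem{All} P. Allen, \emph{Deformations of polarized automorphic Galois representations and adjoint Selmer groups}, Duke Math. J. 165 (2016).
\bibitem{AN} P. Allen, J. Newton, \emph{Monodromy for some rank two Galois representations over CM fields}, Doc. Math. 25 (2020).
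\bibitem{AC} J. Arthur, L. Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Stud. 120 (1989).
\bibitem{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).
\bibitem{Ber} L. Berger, \emph{Construction de $(\varphi,\Gamma)$-modules: repr\'esentations $p$-adiques et $B$-paires}, Algebra Number Theory 2 (2008).
\bibitem{BC} L. Berger, P. Colmez, \emph{Familles de repr\'esentations de de Rham et monodromie $p$-adique}, Ast\'erisque 319 (2008).
\bibitem{Box} G. Boxer, \emph{Torsion in the coherent cohomology of Shimura varieties and Galois representations}, thesis, Harvard (2015).
\bibitem{BP} G. Boxer, V. Pilloni, \emph{Higher Coleman theory}, arXiv:2110.10251.
\bibitem{BHS} C. Breuil, E. Hellmann, B. Schraen, \emph{Une interpr\'etation modulaire de la vari\'et\'e trianguline}, Math. Ann. 367 (2017).
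\bibitem{CG} F. Calegari, D. Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. 211 (2018).
\bibitem{CGH} F. Calegari, D. Geraghty, \emph{Minimal modularity lifting for nonregular symplectic representations}, with an appendix joint with M. Harris, Duke Math. J. 169 (2020).
\bibitem{Car} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012); \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014).
\bibitem{Che} G. Chenevier, \emph{Une application des vari\'et\'es de Hecke des groupes unitaires}, in Shimura varieties, London Math. Soc. Lecture Note Ser. 457 (2020).
\bibitem{CHT} L. Clozel, M. Harris, R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).
\bibitem{DLLZ} H. Diao, K.-W. Lan, R. Liu, X. Zhu, \emph{Logarithmic adic spaces: some foundational results}, Simons Symposia (2023); \emph{Logarithmic Riemann--Hilbert correspondences for rigid varieties}, J. Amer. Math. Soc. 36 (2023).
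\bibitem{FP} N. Fakhruddin, V. Pilloni, \emph{Hecke operators and the coherent cohomology of Shimura varieties}, J. Inst. Math. Jussieu 22 (2023).
\bibitem{FF} L. Fargues, J.-M. Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque 406 (2018).
\bibitem{Fon} J.-M. Fontaine, \emph{Arithm\'etique des repr\'esentations galoisiennes $p$-adiques}, Ast\'erisque 295 (2004).
\bibitem{Fra} J. Franke, \emph{Harmonic analysis in weighted $L_2$-spaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 31 (1998).
\bibitem{GK} W. Goldring, J.-S. Koskivirta, \emph{Strata Hasse invariants, Hecke algebras and Galois representations}, Invent. Math. 217 (2019).
\bibitem{Har} M. Harris, \emph{Automorphic forms and the cohomology of vector bundles on Shimura varieties}, in Automorphic forms, Shimura varieties, and $L$-functions II (1990).
\bibitem{HarSym} M. Harris, \emph{Potential automorphy of odd-dimensional symmetric powers of elliptic curves and applications}, Progr. Math. 270 (2009).
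\bibitem{HLTT} M. Harris, K.-W. Lan, R. Taylor, J. Thorne, \emph{On the rigid cohomology of certain Shimura varieties}, Res. Math. Sci. 3 (2016).
\bibitem{Jor} A. Jorza, \emph{$p$-adic families and Galois representations for $\mathrm{GSp}(4)$ and $\mathrm{GL}(2)$}, Math. Res. Lett. 19 (2012).
\bibitem{KPX} K. Kedlaya, J. Pottharst, L. Xiao, \emph{Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc. 27 (2014).
\bibitem{Kis} M. Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).
\bibitem{LLZ} K.-W. Lan, R. Liu, X. Zhu, \emph{De Rham comparison and Poincar\'e duality for rigid varieties}, arXiv:1912.13030.
\bibitem{Luu} M. Luu, \emph{Deformation theory and local-global compatibility of Langlands correspondences}, Mem. Amer. Math. Soc. 238 (2015).
\bibitem{Mat} K. Matsumoto, \emph{On the potential automorphy and the local-global compatibility for the monodromy operators at $p\neq l$ over CM fields}, arXiv:2312.01551.
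\bibitem{Mok} C. P. Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).
\bibitem{New} J. Newton, \emph{Towards local--global compatibility for Hilbert modular forms of low weight}, Algebra Number Theory 9 (2015).
\bibitem{NT} J. Newton, J. Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).
\bibitem{Pan} L. Pan, \emph{The Fontaine--Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. 35 (2022).
\bibitem{PS} V. Pilloni, B. Stroh, \emph{Cohomologie coh\'erente et repr\'esentations galoisiennes}, Ann. Math. Qu\'e. 40 (2016).
\bibitem{RC} J. E. Rodr\'iguez Camargo, \emph{Locally analytic completed cohomology}, arXiv:2209.01057.
\bibitem{Sch} P. Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013); \emph{Perfectoid spaces: a survey}, Current Developments in Mathematics 2012.
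\bibitem{Sha} F. Shahidi, \emph{On certain $L$-functions}, Amer. J. Math. 103 (1981).
\bibitem{Su} J. Su, \emph{Coherent cohomology of Shimura varieties and automorphic forms}, arXiv:1810.12056.
\bibitem{Tho} J. Thorne, \emph{On the vanishing of adjoint Bloch--Kato Selmer groups of irreducible automorphic Galois representations}, arXiv:2207.04925.
\bibitem{Var} I. Varma, \emph{Local-global compatibility for regular algebraic cuspidal automorphic representations when $\ell\neq p$}, arXiv:1411.2520.
\bibitem{WE} C. Wang-Erickson, \emph{Algebraic families of Galois representations and potentially semi-stable pseudodeformation rings}, Math. Ann. 371 (2018).
\bibitem{Wei} A. Weiss, \emph{On the images of Galois representations attached to low weight Siegel modular forms}, J. Lond. Math. Soc. 106 (2022).
\end{thebibliography}
\end{document}
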